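# Positive solutions in convex domains: one peak in the plane, two in space

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every positive nonlinearity $f$, we prove that every positive solution of $-\Delta u=f(u)$ with zero boundary values in a smooth bounded convex planar domain has exactly one critical point. No stability, symmetry, growth or monotonicity is assumed. In every dimension $n\ge3$ the statement is false, even for stable solutions. We also extend the recent planar uniqueness theorem for the Lane–Emden equation to a class of nonlinearities without scale invariance.

## 1. Introduction

Let $\Omega\subset\mathbb R^n$ be a smooth bounded convex domain, and consider solutions $u\in C^2(\overline\Omega)$ of
$$-\Delta u=f(u),\quad u>0\ \text{ in }\Omega,\qquad u=0\ \text{ on }\partial\Omega. \tag{1}$$
Throughout, $f\in C^1[0,\infty)$, $f>0$ on $(0,\infty)$, and $F(s)=\int_0^sf$. A solution is *stable* if $-\Delta-f'(u)\ge0$ on $H^1_0(\Omega)$.

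For $n=2$ and $f=u^p$ with $p$ large, the estimates of Kamburov and Sirakov [KS] completed the proof that (1) has a single solution, concentrating at one point [DGIP]. Behind this lies a classical question: does convexity of the domain force every solution to have a single peak? The best previous results are the following.

* The critical point is unique if $\Omega$ is also symmetric in $n$ orthogonal directions (Gidas–Ni–Nirenberg [GNN]).
* For **stable** solutions in the plane, the critical point is unique. Cabré and Chanillo [CC] proved this for positively curved boundaries, and De Regibus, Grossi and Mukherjee [DGM] allowed the curvature to vanish. In higher dimensions, [CC] treats domains of revolution.
* Several concentrating problems have no multi-bubble solutions (Grossi–Takahashi [GT]).
* For **pure powers** $f=u^p$, $p>1$, in the plane, the solution is unique and has one critical point. This was proved very recently by Chen, Luo, Peng, Zhong and Zhou [CLPZZ] and by Bartolucci, Cosentino, Dutta and Thizy [BCDT]. Both proofs use scale invariance and Lin's power concavity of ground states [L].

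Concavity methods cannot answer the general question, because superlevel sets need not be convex [HNS], even for stable solutions with $f=e^u$ [Z]. We answer it in every dimension.

**Theorem A.** *Let $n=2$. Every solution of (1) has exactly one critical point, and it is a nondegenerate maximum.*

This covers, for example, all solutions of the Gelfand, mean field and Moser–Trudinger equations, for all parameter values, whatever their energy or Morse index.

**Theorem B.** *For every $n\ge3$ there are a smooth uniformly convex $\Omega\subset\mathbb R^n$, a smooth bounded nondecreasing $f\ge1$, and a stable solution of (1) with a disconnected superlevel set. In particular, it has at least two local maxima.*

Thus the Cabré–Chanillo theorem needs no stability in the plane, and fails in general convex domains of higher dimension.

**Theorem C.** *Let $n=2$, and suppose that $s^2f(s)/F(s)$ is concave on $(0,\infty)$. At every solution of (1), the second Dirichlet eigenvalue of $-\Delta-f'(u)$ is positive. If also $sf(s)>2F(s)$ for $s>0$, then (1) has at most one solution.*

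Pure powers are the case where $s^2f/F$ is linear. Other examples are $F=s^a(1+s)^{-b}$ with $b>0$ and $a\ge b+2$, and $F=s^a\log(1+s)$ with $a\ge2$. Unlike [BCDT], we require a smooth boundary. We do not settle uniqueness for the Lane–Emden equation when $n\ge3$.

**Method.** A potential $W$ of the stress tensor gives surfaces $x\mapsto(W(x)-cx,u(x))$, $c\in\mathbb R$. After a change of height coordinate, they are mean convex where $F(u)>c$. For very negative $c$ they are graphs. We close them with caps and show that, as $c$ increases, they continue to bound immersed solids. A saddle of $u$ would then produce a neck of negative width.

The surfaces generalize Traizet's correspondence for harmonic functions [T], and $c$ plays the role of the López–Ros parameter [LR]. The use of immersed solids follows Cosín–Ros [CR]. The index argument in the cap construction is in the spirit of Gálvez and Mira (see [M]).

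In Sections 2–8, $n=2$.

## 2. Identities and local facts

By elliptic regularity, $u\in W^{3,q}(\Omega)$ for all $q<\infty$. By Hopf's lemma, $\nabla u\ne0$ on $\partial\Omega$. Write $v^\perp=(-v_2,v_1)$ and set
$$g=|\nabla u|,\qquad P=\tfrac12g^2+F(u),\qquad L_s=\{u=s\},\qquad \mathcal R=\{x\in\Omega:g>0\}.$$
Where $g>0$, put $\nu=-\nabla u/g=(\cos\theta,\sin\theta)$, $\tau=\nu^\perp$ and $\Theta=(\theta,P)\in S^1\times\mathbb R$. Let $\kappa$ be the curvature of $\partial\Omega$. The equation gives
$$\nabla P=(u_2u_{12}-u_1u_{22},\ u_1u_{12}-u_2u_{11}),\qquad g^2\nabla\theta=-(\nabla P)^\perp. \tag{2}$$
In particular, $\partial_\nu P=-\kappa g^2$ on $\partial\Omega$.

The rows of $PI-\nabla u\otimes\nabla u$ are curl free. Hence there is $W\in C^2(\overline\Omega;\mathbb R^2)$ with
$$DW=PI-\nabla u\otimes\nabla u,\qquad \Delta W=2f(u)\nabla u.$$
The maps $Y_c=W-cx$ satisfy
$$\tau\cdot dY_c=(P-c)\,\tau\cdot dx,\qquad \nu\cdot dY_c=\Big(g-\frac{P-c}{g}\Big)du. \tag{3}$$

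We use the *similarity principle* [V]. Suppose a vector field $V\in W^{1,q}_{\rm loc}$, $q>2$, satisfies $|\operatorname{div}V|+|\operatorname{curl}V|\le C|V|$ locally on a connected open set. Then either $V\equiv0$, or near each zero
$$V_1-iV_2=az^k+o(|z|^k),\qquad a\ne0,\ k\ge1,$$
where $z$ is the complex coordinate centered at the zero. In the second case the zeros are isolated and have negative index. By Hartman–Wintner [HW], the same expansion holds for $\nabla v$ at a singular zero of a nontrivial solution of $\Delta v+bv=0$ with $b$ bounded.

**Lemma 1.**

(a) *The set $\mathcal R$ is connected and dense. On it, $\Theta$ is open and discrete, with positive local degree. The local degree is at least two where $\nabla P=0$.*

(b) *Let $S$ be a degenerate critical point, with $e_1\in\ker D^2u(S)$. Near $S$, the set $\{u_1=0\}$ consists of $2k\ge4$ arcs leaving $S$ at equal angles, and $\nabla u_1\ne0$ on them away from $S$. Moreover, $P(x_0)=P(S)$ for some $x_0\in\mathcal R$.*

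*Proof.* (a) Density follows from $\Delta u<0$. One component of $\mathcal R$ contains a collar of $\partial\Omega$. For any other component $D$, the field $1_D\nabla u$ would be Lipschitz with compact support. This gives $\int_Df(u)=0$, which is impossible.

By (2), $\operatorname{div}(g^{-2}\nabla P)=0$ and $\det D\Theta=|\nabla P|^2/g^2$. Since $\theta$ is not constant, $\nabla P\not\equiv0$. Integrating the expansion of $\nabla P$ and using (2), we see that $\Theta$ has local degree $k+1$ at a zero of order $k$.

(b) Take $S=0$. The description of the nodal set follows from [HW], since $\Delta u_1+f'(u)u_1=0$. Along a nodal arc, (2) reads
$$dP=-u_2\,(\nabla u_1)^\perp\cdot dx.$$
Orient the arcs away from $S$. The sign of $(\nabla u_1)^\perp\cdot dx$ alternates from one arc to the next, and $u_2=-f(u(S))x_2+o(|x|)$.

If two adjacent arcs point into the open upper half-plane, then $P$ increases along one and decreases along the other. Otherwise there are four arcs, tangent to the axes, and the same conclusion holds for the two vertical ones. So $P-P(S)$ takes both signs on the connected set $\mathcal R$. ∎

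## 3. The first critical level

**In Sections 3–6 we assume $\kappa>0$.** Let $t_*>0$ be the smallest critical value of $u$, and let $c_*=F(t_*)$. For $s<t_*$, the level $L_s$ is a Jordan curve. Let $P_b(\theta)$ be the value of $P$ at the boundary point with normal angle $\theta$.

**Lemma 2.** *$\Theta$ is a $C^1$ diffeomorphism from $\{x\in\overline\Omega:P<c_*\}$ onto $\{(\theta,c):P_b(\theta)\le c<c_*\}$.*

*Proof.* The source contains no critical point of $u$, and $\Theta$ maps it properly into $S^1\times(-\infty,c_*)$. At points of $\partial\Omega$ it is a local diffeomorphism, and it maps these points bijectively onto the part of the graph of $P_b$ below $c_*$.

The degree is zero below the graph, since $P\ge0$, and it changes by one across the graph. All local degrees are positive. Hence points below the graph have no preimage, and points above it have exactly one, at which $\nabla P\ne0$. By openness, points on the graph have no interior preimage. ∎

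For $0<c<c_*$, put $x_c(\theta)=\Theta^{-1}(\theta,c)$ if $P_b(\theta)\le c$. Otherwise let $x_c(\theta)$ be the boundary point with normal angle $\theta$. By Lemma 2, $x_c$ parametrizes counterclockwise a Lipschitz Jordan curve $J_c$, which bounds the closed disc $D_c=\{P\ge c\}$. Define
$$\ell_c(s)=\int_s^{F^{-1}(c)}\sqrt{2(c-F)},\qquad \Gamma_c(\theta)=\big(Y_c+\ell_c(u)\nu\big)(x_c(\theta)).$$
At each point of $J_c$, either $P=c$ or $u=0$. So (3) gives, almost everywhere,
$$\Gamma_c'=\big(\ell_c(u)+(P-c)/\kappa\big)\,\tau, \tag{4}$$
where the second term is present only on $\partial\Omega$. Thus $\Gamma_c$ is a strictly convex curve with outer normal $\nu$.

Its support function $h_c=\Gamma_c\cdot\nu$ satisfies $\partial_ch_c=-x_c\cdot\nu+(\partial_c\ell_c)(u)$, again by (3). Hence, for $c,c'$ bounded away from zero,
$$|h_c-h_{c'}|\le C|c-c'|. \tag{5}$$

Let $\operatorname{wd}(c)=h_c(\pi/2)+h_c(-\pi/2)$ be the vertical width of $\Gamma_c$. Where $P=c$ we have $\ell_c(u)\ge g^3/(3\max f(u))$. Therefore, if $g\ge g_0>0$ on a set $U$ and $\Theta(U)\supset I\times\{c\}$, then
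$$\operatorname{wd}(c)=\frac12\int_{S^1}|\Gamma_c'|\,|\cos\theta|\,d\theta\ \ge\ \frac{g_0^3}{6\max f(u)}\int_I|\cos\theta|\,d\theta. \tag{6}$$

Let $S$ be a critical point at level $t_*$. Choose coordinates centered at $S$ in which $D^2u(S)$ is diagonal and $u_{22}(S)=-\beta<0$ is its smallest eigenvalue. Near $S$, the set $\{u_2=0\}$ is a $C^1$ graph $x_2=r(x_1)$. Put $m(x_1)=u(x_1,r(x_1))$. Then $m'=u_1(x_1,r(x_1))$, so $m\in C^2$ and $m''(0)=u_{11}(S)$. We call $S$ a *pass* if $m\ge t_*$ near $0$.

**Lemma 3.** *If $S$ is not a pass, then it is a nondegenerate maximum, it is the only critical point, and $P<c_*$ elsewhere.*

*Proof.* We have $m''(0)\le0$. If $m''(0)<0$, then $S$ is a nondegenerate maximum, and (2) gives
$$P=c_*-\tfrac12\det D^2u(S)\,|x|^2+o(|x|^2).$$
The connected sets $D_c$ therefore shrink to $S$ as $c\uparrow c_*$. They contain every critical point, so the conclusion follows.

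Suppose $m''(0)=0$. Since $m$ has no critical value below $t_*$, it decreases strictly away from $0$ on one side, say for small $x_1>0$. As $\sqrt{t_*-m}=o(x_1)$, the mean value theorem gives $a_j\downarrow0$ with $m'(a_j)^2=o(t_*-m(a_j))$. At the points $(a_j,\ r(a_j)+y|m'(a_j)|)$, uniformly for bounded $y$ and for large $j$,
$$-\nabla u=|m'(a_j)|\big((1,\beta y)+o(1)\big),\qquad P\le F(m(a_j))+O(m'(a_j)^2)<c_*.$$
So for each $|\theta|<\pi/2$ there are $c_j\to c_*$, $c_j<c_*$, with $x_{c_j}(\theta)\to S$.

By (5), $h_c$ converges uniformly as $c\uparrow c_*$. Its limit equals $Y_{c_*}(S)\cdot(\cos\theta,\sin\theta)$ for $|\theta|<\pi/2$, and by continuity also for $\theta=\pm\pi/2$. Hence $\operatorname{wd}(c)\to0$.

On the other hand, Lemma 1(b) gives $x_0\in\mathcal R$ with $P(x_0)=c_*$. Since $\Theta$ is open, (6) applied to a neighborhood of $x_0$ bounds $\operatorname{wd}(c)$ below. This is a contradiction. ∎

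It remains to exclude the case where every critical point at level $t_*$ is a pass.

## 4. Filled surfaces

A *surface* will mean a $C^2$ immersion $X:\Sigma\to\mathbb R^3$ of a sphere, with a chosen normal field. It is *filled* if $\Sigma=\partial M$ for a compact 3-manifold $M$, and $X$ extends to an immersion of $M$ for which the normal points outward.

We take the second fundamental form $\mathrm{II}$ to be positive for a round sphere with its outer normal. A *contact* is a pair $p,q\in\Sigma$ with the same image, opposite normals, and $\mathrm{II}_p+\mathrm{II}_q\le0$. This sum is the Hessian of the difference of two tangent graphs, so the notion is invariant under ambient diffeomorphisms.

A family of surfaces over a compact parameter interval is *continuous* if it is covered by finitely many patches in which the surfaces are graphs over a fixed disc, varying continuously in $C^2$. Nearby members are then small normal graphs over each other.

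**Lemma 4.** *Let $M$ be a compact manifold with $C^1$ boundary, immersed by $X$ in a Euclidean space of the same dimension, with induced path distance $d$. Let $\varrho$ be a metric on $\partial M$ inducing its topology, and suppose*
$$|X(p)-X(q)|\ge a\,\varrho(p,q)\quad\text{whenever }\varrho(p,q)\le2\eta.$$
*Put $w=\min\{d(p,q):\varrho(p,q)\ge\eta\}>0$. If $w<a\eta$, then $w$ is realized by a straight segment that meets $\partial M$ only at its endpoints $p,q$. It is orthogonal to $\partial M$ there, and $\varrho(p,q)>2\eta$.*

*Proof.* A minimizing pair has $\varrho(p,q)>2\eta$, because $w<a\eta$. If a shortest path met $\partial M$ at an intermediate point $p'$, minimality would give $\varrho(p,p')<\eta$ and $\varrho(p',q)<\eta$, which is impossible. So the path is a segment. Orthogonality follows by varying its endpoints. ∎

**Lemma 5.** *In a continuous family of surfaces without contacts, if one member is filled, then all are.*

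*Proof.* Let $\varrho$ be the intrinsic distance on each surface. Fix $\eta$ so small that all intrinsic discs of radius $4\eta$ in the family are nearly flat graphs. Then Lemma 4 applies with $a=1/2$.

There is $w_0>0$ such that $w\ge w_0$ for every filling of every member. Otherwise Lemma 4 gives doubly normal segments with lengths tending to zero. Each is shortest among nearby parallel segments with endpoints on the boundary, so $\mathrm{II}_p+\mathrm{II}_q\le0$. A subsequence of the endpoint pairs converges to a contact.

Now fix $r<w_0/2$, small compared with $\eta$ and with the radii of curvature in the family. In any filling, consider inward normal segments of length at most $r$. If one returned to the boundary, or two of them met, the boundary points involved would satisfy $d<w_0$, hence $\varrho<\eta$. They would lie in one nearly flat graph, which is impossible for such $r$.

So every filling has an embedded normal collar of width $r$. Attach an outer collar as well. Every normal graph of height less than $r$ bounds a compact region of the enlarged manifold, and is therefore filled. Thus being filled propagates by a uniform step in the parameter. ∎

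## 5. The deformation

By (3), $X_c=(Y_c,u)$ is an immersion on $\{P>c\}$; at critical points of $u$, note that $DY_c=(P-c)I$. We orient it by the normal
$$N_c=\big(-\nabla u,\ F(u)-c-\tfrac12g^2\big).$$

**Lemma 6.** *$X_c$ has no contact in $\{x\in\Omega:F(u)>c\}$.*

*Proof.* Put $A=F(u)-c$, and replace the height $u$ by $z(u)$, where $z'=\sqrt{2(F-c)}$. The immersion $Z=(Y_c,z(u))$ has metric $(P-c)^2|dx|^2$ and unit normal
$$\mathbf n=\frac{(-\sqrt{2A}\,\nabla u,\ A-g^2/2)}{P-c}.$$
From $\Delta W=2f\nabla u$ we get $\Delta Z=-\frac{2f}{\sqrt{2A}}(P-c)\,\mathbf n$. Hence
$$H=\operatorname{tr}\mathrm{II}=\frac{2f(u)}{\sqrt{2A}\,(P-c)}>0, \tag{7}$$
which excludes contacts. ∎

Fix $t_0>0$ such that $3t_0<t_*$ and $L_s$ has positive curvature for $s\le3t_0$. Put $c_0=F(t_0)$.

**Proposition 7.** *Let $c_0<c_1<c_*$ and $0<t_1<F^{-1}(c_1)$, and suppose $P>c_1$ on $\{u\ge t_1\}$. There is a filled surface whose part at heights $\ge t_1$ is exactly $X_{c_1}|_{\{u\ge t_1\}}$.*

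*Proof.* For $c\in[c_0,c_1]$ we have $P>c$ on $\{F(u)\ge c\}$. So we can choose a continuous function $t(c)<F^{-1}(c)$ with $t(c_1)=t_1$, and $\delta>0$, such that
$$P>c\ \text{ on }\{u\ge T\},\qquad T=T(c):=t(c)-3\delta>0.$$
Steps 1–3 construct a surface for each such $c$. They involve a small $\epsilon>0$, independent of $c$.

**Step 1: an auxiliary function.** For $0\le s\le T$ and $Q\ge0$, let $G=\sqrt{2(Q+c-F(s))}$, so that $G^2>2Q$. With $'=-d/ds$, solve
$$Q'=\frac{GQ}{\mu},\qquad \mu'=G-\frac QG,\qquad (Q,\mu)\big|_{s=T}=\big(q,\ \epsilon\sqrt{1+q}\big),\quad q\ge0.$$
Since $\mu'\ge G/2$, the ratio $Q/\mu^2$ does not increase as $s$ decreases. Hence $\mu'\le C(1+\mu)$, and the solution exists down to $s=0$.

For $q>0$, put $\sigma=Q\mu_q/(\mu Q_q)$. Differentiating the system in $q$ gives
$$\sigma'=\frac G\mu\Big(\sigma^2-\sigma+\frac{Q^2}{G^4}\Big),\qquad (\log Q_q)'=\frac{G+Q/G-G\sigma}{\mu}.$$
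Initially $0<\sigma<1/2$. This persists because $0<Q^2/G^4<1/4$. Thus $Q_q>0$ and $\mu_q>0$. The same holds for $q=0$, where $Q\equiv0$ and $\mu_q\equiv\epsilon/2$.

Since $Q\ge q$, we may regard $\mu$ as a $C^2$ function of $(s,Q)\in[0,T]\times[0,\infty)$. It satisfies
$$\mu>0,\qquad\mu_Q>0,\qquad \mu_s+G-\frac QG=\frac{GQ}{\mu}\,\mu_Q. \tag{8}$$
Moreover, $\mu(s,0)-\ell_c(s)$ is constant.

**Step 2: an immersed annulus.** Write $Q=P-c$, so that $g=G(u,Q)$. On $\mathcal A=D_c\cap\{u\le T\}$ define
$$\Phi=Y_c+\mu(u,Q)\,\nu,\qquad V=gQ\nabla u+\mu\nabla P.$$
By (2), (3) and (8),
$$D\Phi=\frac{\mu_Q}{\mu}\,\nu\otimes V-\frac1{g^2}\,\tau\otimes V^\perp,\qquad \det D\Phi=-\frac{\mu_Q}{\mu g^2}|V|^2.$$
Taking the curl of the rows of $D\Phi$ gives $|\operatorname{div}V|+|\operatorname{curl}V|\le C|V|$.

Extend $V$ continuously to the annulus $\{0\le u\le T\}$ by setting $V=\mu(u,0)\nabla P$ where $Q<0$. Then:

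* $V\ne0$ where $Q\le0$, by Lemma 2;
* on $\partial\Omega$, $V\cdot\nu=-g^2(Q_++\mu\kappa)<0$;
* on $L_T$, $V\cdot\nu=-g^2Q+O(\epsilon)<0$.

By the similarity principle, the zeros of $V$ are isolated and have negative index. By Poincaré–Hopf, the indices sum to zero. So there are no zeros, and $\det D\Phi<0$ on $\mathcal A$.

**Step 3: closing the surface.** The curve $Y_c+\mu(u,0)\nu$, taken along $J_c$, is parallel to $\Gamma_c$. By (4) it is strictly convex, with outer normal $\nu$. The map $\Phi|_{J_c}$ moves each of its points outward along the normal by $\mu(u,Q)-\mu(u,0)\ge0$. Hence $\Phi|_{J_c}$ parametrizes a counterclockwise Jordan curve. Since $\Phi$ reverses orientation, it maps the side of $J_c$ lying in $\mathcal A$ locally onto the exterior side of this curve.

Attach to $D_c$ the closed Jordan domain bounded by $\Phi(J_c)$, and let $\Phi$ be the identity on that domain. This gives a sphere $\Sigma$. On $\{u\ge T\}$ set
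$$\Phi=Y_c+\epsilon\,\xi(u-T)\sqrt{1+Q}\;\nu,$$
where $\xi$ is a smooth cutoff with $\xi(0)=1$ and $\xi=0$ on $[\delta,\infty)$. For $T\le u\le F^{-1}(c)$ we have $\det DY_c=Q(F-c-g^2/2)<0$. So for small $\epsilon$, $\Phi$ is a local homeomorphism on the whole closed disc
$$\Sigma^-=\Sigma\setminus\{F(u)>c\}.$$

Choose a smooth nondecreasing function $\zeta$ that is constant on $(-\infty,3\delta/2]$ and equals the identity on $[2\delta,\infty)$. Put $X=(\Phi,\ T+\zeta(u-T))$, with the same constant height on the attached domain.

The seams $J_c$ and $L_T$, and the cutoff region, are mapped into a horizontal plane. Using $\Phi$ as a chart there makes $X$ a $C^2$ surface. It equals $X_c$ at heights $\ge t(c)$. All the data, including the local inverses of $\Phi$, depend continuously on $c$, so these surfaces form a continuous family.

On $\Sigma^-$ the tangent plane is never vertical. The normal points downward on $\partial\Sigma^-$, hence on all of $\Sigma^-$. So there are no opposite normals at heights $\le F^{-1}(c)$. Together with Lemma 6, this shows that $X$ has no contact.

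**Step 4: deformation to an embedding.** For $c<c_0$, keep the cap $X|_{\Sigma^-}$ constructed for $c_0$. On $\{u\ge t_0\}$ use
$$\big(Y_{c_0}+(c_0-c)\,\omega(u)\,x,\ u\big),$$
where $\omega\ge0$ is smooth, vanishes near $t_0$, and equals $1$ on $[2t_0,\infty)$.

For $t_0\le s\le3t_0$, the section at height $s$ has tangent $(P-c_0+(c_0-c)\omega(s))\tau$, a positive multiple of $\tau$. It is therefore an embedded convex curve. The cap is embedded too, because a local homeomorphism of a closed disc into the plane that is injective on the boundary is injective. Above height $2t_0$ the surface is $X_c$, with $F(u)>c$. So the extended family has no contacts.

When $-c>\operatorname{Lip}W$, the map $Y_c$ is injective and the surface is embedded. Its normal points upward at a highest point, so it is filled. Lemma 5 now shows that every member of the family is filled. ∎

## 6. Proof of Theorem A when $\kappa>0$

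By Lemma 3, it suffices to derive a contradiction when every critical point at level $t_*$ is a pass.

Near a pass, $\beta=f(t_*)+m''(0)\ge f(t_*)$, and
$$u_2^2=(2\beta+o(1))(m-u),\qquad m-u\ge t_*-u.$$
By compactness it follows that
$$g^2\ge(2-o(1))\,(c_*-F(u))\quad\text{uniformly as }u\uparrow t_*. \tag{9}$$

Since $m-t_*\ge0$ is $C^2$ and vanishes at $0$, we also have $|m'|\le C\sqrt{m-t_*}$ near $0$. Thus on $\{u<t_*\}$ near a pass, $u_2\neq0$ and $|u_1|\le|m'|+C|x_2-r(x_1)|\le C|u_2|$. By compactness there are $\eta,a_0>0$ such that
$$\text{on each arc of }L_s\ (s<t_*)\text{ of length}\le2\eta,\quad \tau\cdot e\ge a_0\ \text{ for some unit vector }e. \tag{10}$$

For small $\varepsilon>0$, put $c=c_*-\varepsilon$ and define $t_1$ by $F(t_1)=c_*-9\varepsilon$. For $t_1\le s<t_*$, write $y(s)=(c_*-F(s))/\varepsilon\in(0,9]$. By (9),
$$g^2\ge\varepsilon y,\qquad P-c\ge\varepsilon/2\qquad\text{on }L_s. \tag{11}$$
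So Proposition 7 applies with $c_1=c$. Let $M$ be the resulting filling.

For $t_1<s<t_*$, the slice $M_s$ at height $s$ is a compact flat 2-manifold. Its boundary is $L_s$, immersed by $Y_c$, with outer normal $\nu$. Let $\varrho$ be the arclength distance on $L_s\subset\Omega$. By (3), (10) and (11), Lemma 4 applies to $M_s$ with $a=a_0\varepsilon/2$. Let $w(s)>0$ be the corresponding minimum. It is lower semicontinuous in $s$, by compactness of paths of bounded length in $M$.

*The neck closes at the pass.* Near a pass $S$, the solid $M$ is the region below the graph of $u\circ Y_c^{-1}$. For $s$ near $t_*$, the $x_2$-axis meets $L_s$ in two points near $S$. Their tangents are almost opposite, so (10) gives $\varrho>2\eta$. The image under $Y_c$ of the segment between them lies in $M_s$. Therefore $w(s)\to0$ as $s\uparrow t_*$.

*The width of the neck below the pass.* By (3) and (11), the outward speed of $\partial M_s$ with respect to $s$ is
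$$\frac g2-\frac{F(s)-c}{g}\ \ge\ \frac g2-\frac\varepsilon g\ \ge\ \sqrt\varepsilon\Big(\frac{\sqrt y}2-\frac1{\sqrt y}\Big).$$
Define
$$B(s)=\int_s^{t_*}\sqrt\varepsilon\,\Big(\frac2{\sqrt{y(t)}}-\sqrt{y(t)}\Big)dt=\frac{\varepsilon^{3/2}}{f(t_*)}\Big(4y^{1/2}-\frac23y^{3/2}+o(1)\Big),$$
where $y=y(s)$ and the error is uniform as $\varepsilon\to0$. Fix $\varepsilon$ so small that $\max B<a\eta$ and $B(t_1)<0$.

Suppose $w(s)<a\eta$, and take the segment given by Lemma 4. Translate its line vertically to a nearby height $s'<s$. This gives a segment in $M_{s'}$ whose endpoints lie on the boundary and still satisfy $\varrho>\eta$. The speed bound at the two endpoints yields
$$w(s')\le w(s)+B(s')-B(s)+o(s-s'). \tag{12}$$

Choose $\lambda>0$ so small that $\tilde B(s)=B(s)+\lambda(1+t_*-s)$ still satisfies $\max\tilde B<a\eta$ and $\tilde B(t_1)<0$. The set $\{s\in(t_1,t_*):w(s)\le\tilde B(s)\}$ contains all $s$ near $t_*$. Its infimum exceeds $t_1$, since $w>0$, and belongs to the set by lower semicontinuity. But then (12) shows that slightly smaller values also belong to it. This contradiction proves Theorem A when $\kappa>0$. ∎

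The proof also shows that, if $S$ is the critical point, then $(\theta,P)$ are global coordinates on $\overline\Omega\setminus\{S\}$.

## 7. Vanishing curvature

We first approximate, following [CLPZZ, BCDT]. Extend $f$ to a $C^1$ function on $\mathbb R$. In polar coordinates about an interior point, $\partial\Omega$ is $r=1/\rho(\varphi)$, with $\rho+\rho''\ge0$.

Let $\phi_1,\dots,\phi_d$ be a basis of the Dirichlet kernel of $-\Delta-f'(u)$. By unique continuation, their normal derivatives are linearly independent on a boundary arc where $\kappa>0$. Choose perturbations $\rho_1,\dots,\rho_d$ of $\rho$, compactly supported in that arc, whose normal velocities $\xi_i$ make the matrix $\big(\int_{\partial\Omega}\xi_i\,\partial_\nu u\,\partial_\nu\phi_j\big)$ invertible.

Pull back to $\Omega$ the equation on the domain defined by $\rho+\epsilon+\sum a_i\rho_i$. For $q>2$, its derivative in $(u,a)$ maps $(W^{2,q}\cap W_0^{1,q})\times\mathbb R^d$ onto $L^q$. The implicit function theorem and Schauder estimates give solutions $u_j$ on positively curved domains $\Omega_j$, converging to $u$ in $C^2$ after pullback. They are positive by Hopf's lemma for $u$.

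Each $u_j$ has exactly one critical point. Nondegenerate critical points persist under this approximation, so it suffices to show that $u$ has no degenerate critical point $S$. Suppose it has one. Take $e_1\in\ker D^2u(S)$, put $c=P(S)$, and let $x_0$ be given by Lemma 1(b).

Since $\Theta$ has positive local degree at $x_0$, the images under $\Theta_j$ of a small neighborhood of $x_0$ contain a fixed neighborhood of $\Theta(x_0)$. Hence $c<\liminf\max P_j$, and (6) gives
$$\liminf_j\operatorname{wd}_j(c)>0. \tag{13}$$

The nodal set of $\partial_1u_j$ is a single arc. It consists of the two halves $\theta_j=\pm\pi/2$, and $P_j$ is monotone on each half. Let $B$ be a small disc centered at $S$. By Lemma 1(b), for large $j$ this arc meets $B$ in $k\ge2$ subarcs, each passing within $o(1)$ of $S$. Choose points $y_j,y_j'\to S$ on two consecutive subarcs. After passing to a subsequence, one of two cases occurs.

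*The points lie on different halves.* Then the corresponding points of the curves $\Gamma$, with normals $\pm e_2$ and at parameters $P_j(y_j),P_j(y_j')\to c$, both tend to $Y_c(S)$. By (5), $\operatorname{wd}_j(c)\to0$, contradicting (13).

*The points lie on the same half.* Then $P_j\to c$ uniformly on the piece between them. A Hausdorff limit of these pieces is a continuum on which $u_1=0$ and $P=c$. Since $\Theta$ is discrete, this continuum misses $\mathcal R$, and so it stays away from $\partial\Omega$. It contains two different nodal arcs from $S$ to $\partial B$, whose ends are joined by a continuum outside $B$. It therefore separates $\Omega$, contradicting Lemma 1(a).

This completes the proof of Theorem A. ∎

## 8. Proof of Theorem C

Put $K=sf/F$ and $\alpha(s)=F(s)^{-1/2}\int_0^sF^{1/2}$. Recall that $s\,v(s)$ is convex in $s$ if and only if $v$ is convex in $1/s$. So $K$ is concave in $1/s$, and
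$$\frac{\alpha(s)}s=\int_0^1\exp\Big(-\frac12\int_r^1K(ts)\frac{dt}t\Big)dr$$
is convex in $1/s$. Hence $\alpha$ is convex. Equivalently, $\gamma=\alpha f/F=2(1-\alpha')$ is nonincreasing. Only this property is used in Steps 1–3.

Normalize $W$ so that the origin lies inside the convex curve $W(\partial\Omega)$. Put
$$b=F(u)-\tfrac12g^2,\qquad \psi=\alpha(u)\,b-W\cdot\nabla u.$$

**Step 1: $\psi\ge0$.** By approximation we may assume $\kappa>0$. Take the filling for $c=0$ from Step 4 of Proposition 7. Replace its part below height $3t_0$ by the union of the convex discs bounded by the curves $W(L_s)$, $0\le s\le3t_0$. Then change the height to $z=\int_0^u\sqrt{2F}$. We obtain an immersed solid $M$ bounded by $Z=(W,z)$ and a flat convex base. Regarding $\gamma$ as a function of $z$, (7) becomes
$$H=\frac{\gamma(z)}z(1+\mathbf n_3). \tag{14}$$

For a unit vector $e$ with $e_3\ge0$, lift the ray from the origin in direction $e$ to $M$, until it first meets the surface. Call its endpoint *visible*, and let $R(e)$ be its length. The function $R$ is positive and lower semicontinuous. So $|Z|/R(Z/|Z|)$ attains a maximum $\Lambda$ on $\overline\Omega$, and it equals $1$ on $\partial\Omega$.

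Suppose $\Lambda>1$ is attained at $y$, and let $x$ be the visible point on the ray through $Z(y)$. The sheet of $Z/\Lambda$ near $y$ lies on lifted rays. It therefore touches the sheet of $Z$ at $x$ from the inside. Both sheets have $H>0$, so their normals agree.

The rescaled sheet has mean curvature $\gamma(\Lambda z)(1+\mathbf n_3)/z$, which is at most the right side of (14). By the strong maximum principle, the two sheets coincide locally. So the set where the maximum is attained is open and closed in $\overline\Omega$, which contradicts the boundary value.

Thus $\Lambda=1$. If $x$ is visible and $x'$ is near $x$, the lifted ray now reaches $x'$, so $x'$ is visible. Limits of visible points are visible as well. Hence all points are visible, and
$$0\le Z\cdot\mathbf n=\sqrt{2F}\,\psi/P.$$

**Step 2: a positive operator.** Define
$$\mathcal Jv=\operatorname{div}(P^{-2}\nabla v)+P^{-2}\big(f'(u)-2P^{-1}\det D^2u\big)v.$$
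We have $D^2u\,\nabla P=-(\det D^2u)\nabla u$ and $\Delta P=-2\det D^2u$. With $E=\nabla P\cdot\nabla u$, these identities give $\mathcal Ju_i=0$ and
$$P^2\mathcal J(W\cdot\nabla u)=3fg^2-2fF-4FE/P,$$
$$P^2\mathcal Jb=f'(2g^2+b)-2f^2-2fE/P,$$
$$P^2\mathcal J(\alpha b)=\alpha P^2\mathcal Jb+b(\alpha''g^2-\alpha'f)+4\alpha'fg^2-4\alpha'FE/P.$$
Substituting $\alpha f=2F(1-\alpha')$ and its derivative, we obtain
$$\mathcal J\psi=-2\alpha''(u)\le0.$$
Since $\psi\ge0$, and $\psi=g\,W\cdot\nu>0$ on $\partial\Omega$, we have $\psi>0$ on $\overline\Omega$. Hence the quadratic form $\mathcal Q^*$ of $-\mathcal J$ is coercive on $H_0^1(\Omega)$.

**Step 3: the second eigenvalue.** Let $\mathcal Q$ be the quadratic form of $-\Delta-f'(u)$, and let $S$ be the critical point. Suppose first that $\kappa>0$, and use the coordinates $(\theta,P)$. Given $\phi\in C_c^1(\Omega\setminus\{S\})$, put
$$v=\phi/g,\qquad \chi=\int_{P_b(\theta)}^Pv\,dP,\qquad \chi_*=\chi(\cdot,c_*),\qquad \tilde v=Pv-\chi.$$
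The function $g\tilde v$ is Lipschitz and vanishes near $\partial\Omega$.

Both operators annihilate $g\cos\theta$ and $g\sin\theta$. Integrating by parts and using $d\theta\,dP=g^2|\nabla\theta|^2dx$, we find
$$\mathcal Q(\phi)=\iint(v_\theta^2-v^2+g^4v_P^2)\,d\theta\,dP,\qquad \mathcal Q^*(g\tilde v)=\iint\frac{\tilde v_\theta^2-\tilde v^2+g^4\tilde v_P^2}{P^2}\,d\theta\,dP.$$
Now $\tilde v_P=Pv_P$ and $\tilde v^2/P^2=v^2-\partial_P(\chi^2/P)$. The latter identity also holds for the $\theta$-derivatives. Therefore
$$\mathcal Q(\phi)=\mathcal Q^*(g\tilde v)+\frac1{c_*}\int_{S^1}\big(\chi_*'^2-\chi_*^2\big)\,d\theta. \tag{15}$$
By Wirtinger's inequality, the last term is nonnegative under the single linear condition $\int\chi_*=0$.

Now allow $\kappa\ge0$, and take the approximations $u_j$ of Section 7. Their forms $\mathcal Q_j^*$ are uniformly coercive, by Step 2 and the convergence of the coefficients.

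Suppose the second eigenvalue is nonpositive. Approximate the first two eigenfunctions in $H^1$ by functions in $C_c^\infty(\Omega\setminus\{S\})$. Taking linear combinations and a subsequence, we get test functions $\phi_j\to\phi\ne0$ with $\int\chi_{*,j}=0$ and $\limsup\mathcal Q_j(\phi_j)\le0$. Here $\phi$ lies in the span of the two eigenfunctions.

By (15), $g_j\tilde v_j\to0$ in $H^1$. The relation $\tilde v_P=Pv_P$ then gives $\nabla P\cdot\nabla(\phi/g)=0$ in the limit. Near a boundary point with $\kappa>0$, the field $\nabla P$ is transversal to $\partial\Omega$. So $\phi$ vanishes on an open set, contradicting unique continuation.

**Step 4: uniqueness.** Suppose $K>2$. Then $s(K-2)$ is positive and concave on $(0,\infty)$, hence nondecreasing. So $sK'\ge2-K$, and
$$\frac{sf'}f=K-1+\frac{sK'}K>1.$$
Thus $\mathcal Q(u)<0$. By Step 3, every solution is nondegenerate with Morse index one, and so has fixed point index $-1$.

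Since $f(s)/s$ is strictly increasing, the existence of a solution implies $f'(0)<\lambda_1(\Omega)<\lim_{s\to\infty}f(s)/s$. Also $K$ is bounded at infinity, so $f$ has polynomial growth. Under these conditions, the a priori estimate and index computation of de Figueiredo, Lions and Nussbaum [FLN] show that the positive solutions form a compact set of total index $-1$. So there is only one. ∎

## 9. Proof of Theorem B

We use a long, slowly varying domain, as in [Z]. The new point is that, for $n\ge3$, the cross-section with the highest torsion function need not be the one with the lowest first eigenvalue.

**The domain.** For $s>0$, let $E_s=\{(y_1,y')\in\mathbb R^{n-1}:y_1^2/s+|y'|^2<1\}$. Let $\lambda(s)$ be its first Dirichlet eigenvalue. The maximum of its torsion function is $T(s)=\frac1{2(1/s+n-2)}$.

As $s\to0$, $\lambda T\to\pi^2/8$. Rayleigh's bound $j_{\nu,1}^2>4(\nu+1)\sqrt{\nu+2}$ gives $\lambda(1)T(1)>\sqrt2>\pi^2/8$. Hence $(\lambda T)'(s_0)\ne0$ for some $s_0>0$.

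Choose a quadratic polynomial $p$ with $p(s_0)=1$ and $(pT)'(s_0)=0$. Take $p''$ so negative that $\{p\ge0\}\subset(0,\infty)$ and $pT$ has a strict local maximum at $s_0$. The function $y_1^2/s+|y'|^2-p(s)$ has positive definite Hessian for $s>0$. Therefore
$$\Omega_\epsilon=\Big\{(y,x_n):\ x_n>0,\ \frac{y_1^2}{\epsilon x_n}+|y'|^2<p(\epsilon x_n)\Big\}$$
is smooth, bounded and uniformly convex.

Its section $\omega_s$ at $x_n=s/\epsilon$ has torsion maximum $m(s)=p(s)T(s)$ and first eigenvalue $\Lambda(s)=\lambda(s)/p(s)$. Since $m'(s_0)=0$, we have $\Lambda'(s_0)\ne0$. Choose $s_1$ and $\mu$ with $\Lambda(s_1)<\mu<\Lambda(s_0)$. Then choose $s_-<s_0<s_+$ such that $\Lambda>\mu$ on $[s_-,s_+]$ and $m(s_\pm)<m(s_0)$. In particular, $s_1\notin[s_-,s_+]$.

**The nonlinearity.** For $s\in\{s_-,s_0,s_+\}$, let $v_s$ solve $-\Delta v_s=1+\mu v_s$ in $\omega_s$ with zero boundary values. Let $L$ be the largest of their maxima, so that $L\ge m(s_0)$.

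Fix a smooth bounded domain $D\Subset\omega_{s_1}\times\mathbb R$ with $\lambda_1(D)<\mu$. Let $\phi$ be its first eigenfunction, with $\max\phi=1$. For large $A$, take a smooth $f$ such that
$$f=1\text{ on }(-\infty,L],\qquad 0\le f'\le\mu,\qquad f'=\mu\text{ on }[L+1,A],\qquad f'=0\text{ on }[A+1,\infty).$$
The energy $J(v)=\int_D\big(\frac12|\nabla v|^2-F(v)\big)$ satisfies
$$J(A\phi)=\tfrac12A^2(\lambda_1(D)-\mu)\int_D\phi^2+O(A)<-L|D|$$
once $A$ is large. Fix such an $A$. Functions $v\le L$ have $J(v)\ge-L|D|$. So a minimizer $\underline u$ of $J$ on $H_0^1(D)$ is a positive solution in $D$ with $\max\underline u>L$.

**The solution.** Since $f$ is bounded and nondecreasing, (1) has a maximal solution $u_\epsilon$ in $\Omega_\epsilon$, which lies above every subsolution. It is stable: otherwise, adding a small multiple of the first eigenfunction of the linearized operator would give a larger subsolution.

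For small $\epsilon$, the translate $D+(s_1/\epsilon)e_n$ lies in $\Omega_\epsilon$. The corresponding translate of $\underline u$, extended by zero, is a subsolution. Hence $u_\epsilon>L$ at some point with $\epsilon x_n\notin[s_-,s_+]$.

Now let $s\in\{s_-,s_0,s_+\}$. The solutions $u_\epsilon$ are uniformly bounded, because $f$ is bounded and the domains lie in a fixed slab. By elliptic estimates, along subsequences $u_\epsilon(y,s/\epsilon+x_n)$ converges, locally uniformly up to the boundary, to a bounded solution $U\ge0$ in $\omega_s\times\mathbb R$ with zero boundary values.

We have $-\Delta U\le1+\mu U$ and $\mu<\Lambda(s)$. The maximum principle for bounded functions in the cylinder gives $U\le v_s\le L$. Then $-\Delta U=1$, so $U$ is the torsion function of $\omega_s$. Therefore
$$\max_yu_\epsilon(y,s/\epsilon)\to m(s).$$

Choose $t$ with $\max\{m(s_-),m(s_+)\}<t<m(s_0)$. For small $\epsilon$, the set $\{u_\epsilon>t\}$ misses both hyperplanes $x_n=s_\pm/\epsilon$. It contains points between them and points outside them. So it is disconnected, and each component contains a local maximum. ∎
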